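\documentclass[centertags,leqno]{article}

\usepackage{amsmath,amssymb,latexsym,theorem}

\theoremstyle{plain}
{\theorembodyfont{\slshape}
  \newtheorem{thm}{Theorem}[section]
  \newtheorem{cor}[thm]{Corollary}
  \newtheorem{lem}[thm]{Lemma}
  \newtheorem{prop}[thm]{Proposition}}
{\theorembodyfont{\rmfamily}
  \newtheorem{defn}[thm]{Definition}
  \newtheorem{exa}[thm]{Example}}

\renewcommand{\em}{\sl}
\newcommand{\proof}{{\bf Proof:\ }}
\newcommand{\Endproof}{\hspace*{\fill}$\Box$\vspace{1ex}}

\makeatletter
\renewcommand{\subsection}{\@startsection{subsection}{2}%
  {\z@}{-3.25ex plus -1ex minus-.2ex}{-1em}{\bf}}
\makeatother

\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
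\newcommand{\Cc}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\olog}{\Omega_{\log}}
\newcommand{\diff}{{\rm d}}
\newcommand{\Ad}{{\rm Ad}}
\newcommand{\Vac}{{\rm Vac}}
\newcommand{\vol}{{\rm vol}}
\newcommand{\Fr}{{\rm Fr}}
\newcommand{\adm}{{\rm adm}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Sym}{Sym}

\title{The number of ordinary indigenous bundles\\ on an arbitrary curve}
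\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  We show that every smooth curve of type $(g,r)$ in characteristic $p$
  carries, asymptotically for $p\to\infty$, as many nilpotent ordinary
  indigenous bundles as the generic curve. The estimate is uniform in the
  curve, and the number in question has order of magnitude $p^{3g-3+r}$. The
  same count holds for deformation data with signature $(0,\ldots,0)$. For
  $\PP^1$ minus any four points, all but $o(p)$ of the $p$ nilpotent
  indigenous bundles are ordinary.

\vspace{1ex}
\noindent {\sl\small Mathematics Subject Classification} (2020): Primary
14H25, 14H60.
\end{abstract}

\section{Introduction}

The purpose of this paper is to count the nilpotent ordinary indigenous
bundles on an arbitrary hyperbolic curve of large characteristic. We find
that the answer is asymptotically independent of the curve.

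Fix $(g,r)$ with $2g-2+r>0$ and put $n:=3g-3+r$. Let $X$ be a smooth
projective curve of genus $g$ with $r$ marked points over an algebraically
closed field of characteristic $p>2$. The indigenous bundles on $X$ with
nilpotent $p$-curvature form a finite scheme of length $p^n$
(\cite{Mochizuki1}). A point of this scheme is {\em admissible} if the
$p$-curvature has no zero, and {\em ordinary} if it is a reduced point.
Ordinary points are admissible. By the correspondence of Bouw and Wewers
(\cite{BW}, Theorem 4.11), the admissible points are the deformation data
with signature $(0,\ldots,0)$ at the marked points. The ordinary points are
the input for Mochizuki's $p$-adic uniformization. A curve which has one is
called {\em hyperbolically ordinary}, and Mochizuki asks whether every curve
has this property (\cite{Mochizuki2}, Introduction, \S 2.1).

The generic curve is well understood. It is hyperbolically ordinary
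(\cite{Mochizuki1}), and its ordinary bundles can be counted by degeneration
(\cite{Mochizuki2}, Chapter V; see \cite{Hoshi2} for another method if
$p=3$). On a special curve these bundles may collide, or their $p$-curvature
may acquire zeros. The published results known to us give the survival of at
least one of them in particular cases. Bouw and Wewers treat $\PP^1$ minus
four points (\cite{BW}, Proposition 6.4). Hoshi treats small characteristics,
for instance hyperelliptic curves of genus at most five for $p=3$
(\cite{Hoshi1}).

Let $\nu(p)$ be the number of admissible points for the generic curve of type
$(g,r)$, counted with multiplicity. No curve has more than $\nu(p)$ ordinary
points, and $(p/6)^n\leq\nu(p)\leq p^n$. Our main result (Theorem
\ref{mainthm}) is that
\[
  \#\{\text{nilpotent ordinary indigenous bundles on }X\}
  \;=\;(1-o(1))\,\nu(p)
\]
for $p\to\infty$, uniformly for {\em all} smooth curves $X$ of type $(g,r)$.
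In particular, for a given type Mochizuki's question has a positive answer
for all but finitely many $p$. The proof gives no explicit error term, and we
do not settle the question for the remaining primes.

In \S \ref{hitchinsec} we let the functions on the space of indigenous
bundles act as differential operators on the moduli stack of rank two
bundles, following Beilinson and Drinfeld \cite{BD}. The Hasse invariant
becomes an operator of order $p-1$. We identify it with a Hecke operator and
deduce commutation relations which do not depend on $p$. This step is modeled
on the Hecke property of \cite{BD}, and on its treatment in characteristic
$p$ by Bezrukavnikov and Travkin \cite{BT}. In \S \ref{bimodsec} the
relations are used to make the de Rham cohomology of the universal indigenous
bundle into a bimodule. Its sub-bimodules are controlled by the periods of
spectral curves.

In \S \ref{admsec} we bound the loss caused by zeros of the $p$-curvature.
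The tools are the inverse Cartier transform of \cite{OV} and B\'ezout's
theorem. In \S \ref{ordsec} we bound the loss caused by collisions, by
applying a Harder--Narasimhan argument to high tensor powers of the bimodule.
The use of semistability and tensor powers is inspired by \cite{FW}, and the
use of limiting ranks by the uniqueness of rank functions on simple
Noetherian rings (\cite{JL}).

\section{Indigenous bundles in characteristic $p$}

\subsection{}

Let $X$ be a smooth projective curve of genus $g$ over an algebraically
closed field $k$ of characteristic $\neq2$, and let $D$ be the sum of $r$
distinct marked points. We assume that $n\geq1$, unless stated otherwise. Put
$\olog:=\Omega_X(D)$, and let $\phi_1,\ldots,\phi_n$ be a basis of
$Q:=H^0(X,\Omega_X^{2}(D))$.

Indigenous bundles are taken up to equivalence, and have logarithmic
monodromy at the marked points. They are the same as projective connections
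$\partial^2-q$ which are regular outside $D$ and satisfy $q=-1/(4t^2)+O(1/t)$
in a local parameter $t$ at a marked point (\cite{Mochizuki1}, \S I.2). They
form an affine space $S$ under $Q$. We choose an origin $q^\circ$ and write
\[
  q=q^\circ+\bar q,\qquad \bar q=\sum_j\beta_j\phi_j,\qquad
  \OO(S)=k[\beta_1,\ldots,\beta_n].
\]
Locally, the flat bundle is given by
$\nabla=\partial-\left(\begin{smallmatrix}0&1\\q&0\end{smallmatrix}\right)$.
Let $\Ad$ be the bundle of its traceless endomorphisms on $X\times S$, and put
\[
  \Hc:=\mathbb{H}^1\bigl(X\times S,\;
     \Ad\stackrel{\nabla}{\longrightarrow}(\Ad\otimes\olog)'\bigr).
\]
The prime denotes the forms whose residues lie in the image of
$\ad({\rm res}\,\nabla)$. The module $\Hc$ describes the first order
deformations of the flat bundle with nilpotent residues. The Hodge filtration
shows that its formation commutes with base change and gives an exact
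sequence
\[
  0\to Q\otimes\OO(S)\to\Hc\to Q^\vee\otimes\OO(S)\to0
\]
(loc.\ cit.). So $\Hc$ is free of rank $2n$.

\subsection{}\label{charpsec}

Suppose that $k$ has characteristic $p=2m+1$. Let $\partial$ be the
derivation with respect to an \'etale coordinate, and let $\Psi:=-\nabla^p$
be minus the $p$-curvature. Since $\Psi$ is traceless and horizontal,
\begin{equation}\label{Psieq}
  \Psi=\begin{pmatrix}-H'/2&H\\qH-H''/2&H'/2\end{pmatrix},\qquad
  V:=-\det\Psi=qH^2+\tfrac14H'^2-\tfrac12HH''.
\end{equation}
The {\em Hasse invariant} $H$ is a section of $\olog^{p-1}$. Both $H$ and $V$
are polynomials in $q$ and its derivatives, with terms of highest degree
$q^m$ and $q^p$. We have $V=\sum V_j\phi_j^p$, where $V_j\in\OO(S)$ is
$\beta_j^p$ plus terms of lower degree. The nilpotent indigenous bundles form
the scheme
\[
  N:=\Spec A,\qquad A:=\OO(S)/(V_1,\ldots,V_n).
\]
These schemes form a finite flat family of degree $p^n$ over the stack of
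marked curves, and even over the stack of stable marked curves
(\cite{Mochizuki1}, Theorem II.2.3).

Replacing $\nabla$ by $\nabla-\epsilon v$, with $\epsilon^2=0$, changes $\Psi$
by $\epsilon(\ad\nabla)^{p-1}v$. So it changes $V$ by $\epsilon C(v)$, where
\begin{equation}\label{Ceq}
  C(v):=\partial^{p-1}\tr(v\Psi).
\end{equation}
This defines a linear map $C:\Hc\to\bigoplus_j\OO(S)\phi_j^p$. Let
$I\subset A$ be the ideal generated by its $n\times n$ minors. The minor
belonging to $Q\subset\Hc$ is $J:=\det(\partial V_j/\partial\beta_l)$. A point
of $N$ is ordinary if and only if $J$ does not vanish there.

A zero of $\Psi$ is an unmarked point, and its order is at least $p$ because
$\Psi$ is horizontal. All $C(v)$ vanish at such a point, while $Q$ has no base
point. Hence ordinary points are admissible.

\begin{lem}\label{J2lem}
  The number of ordinary points of $N$ is $\dim_kJ^2A$.
\end{lem}

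\proof The algebra $A$ is a finite complete intersection. By a theorem of Tate
(\cite{MR}, Appendix), the $A$-module $\Hom_k(A,k)$ is free of rank one, and
the trace is $J$ times a generator. So $J$ kills the nilradical. In a
nonreduced local factor of $A$ the element $J$ is itself nilpotent, and
therefore $J^2=0$. In a reduced factor it is a unit. \Endproof

\begin{defn}
  We denote by $\nu(p)$ the length of the admissible part of $N$ for the
  generic curve of type $(g,r)$ in characteristic $p$.
\end{defn}

\section{Relation with the quantum Hitchin system}\label{hitchinsec}

\subsection{}\label{limitsec}

In this section and the next we fix a sequence of curves $X_i/k_i$ of type
$(g,r)$, with characteristics $p_i\to\infty$, and a nonprincipal ultrafilter.
The words `almost all $i$' and all limits refer to this ultrafilter. The
$X_i$ define a marked curve over the ultraproduct of the $k_i$. It descends to
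a curve $X$ over a countable algebraically closed subfield $k$, of
characteristic zero. Any finite amount of algebraic data over $k$ is defined
over a finitely generated subring, which maps to $k_i$ for almost all $i$. We
call the result the {\em reduction} of the data. The reduction of $X$ is
$X_i$. When working with one reduction we write $p=2m+1$ for $p_i$, and assume
that $p>3$.

Let $X^\circ\subset X-D$ be an affine open subset with an \'etale coordinate
$y$. Put $\OO^\circ:=\OO(X^\circ)$ and $\partial:=\partial/\partial y$.

Let $\B$ be the stack of rank two bundles $E$ on $X$ with trivial determinant
and with a line in the fiber at each marked point. It is smooth and
irreducible of dimension $n$, with generic stabilizer $\pm1$. Let $K$ be its
function field and $s_1,\ldots,s_n$ a transcendence basis. Using
$\vol:=\diff s_1\cdots\diff s_n$, we identify the rational differential
operators on half-densities with
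\[
  \D:=K[\partial_1,\ldots,\partial_n],\qquad\partial_j:=\partial/\partial s_j.
\]
In the reduction $\D_i=K_i[\partial_1,\ldots,\partial_n]$ we do not impose
$\partial_j^p=0$. Since $-m\equiv1/2\pmod p$, the ring $\D_i$ acts on rational
sections of $\omega_\B^{-m}$.

Symbols lie in $K[\xi]=K[\xi_1,\ldots,\xi_n]$. A cotangent vector $\xi$ is a
traceless Higgs field $\Phi$ on $E$ whose residues kill the given lines. The
Hitchin map $\bar q=-\det\Phi$ makes the $\beta_j$ into quadratic forms in
$\xi$. The following fact is well known (compare \cite{Laumon}).

\begin{lem}\label{freelem}
  The forms $\beta_j$ have no nontrivial common zero. Hence $K[\xi]$ is free
  of rank $2^n$ over $K[\beta]$.
\end{lem}

\proof Let $L$ be a line subbundle of the geometric generic bundle $E$, and let
$D'\subset D$ be the set of points where it passes through the given line. The
stack of such pairs, with $D'$ and $\deg L$ fixed, is smooth. By generic
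smoothness its map to $\B$ is submersive at $(E,L)$. This means that
$H^1(X,\Hom(L,E/L)(-D'))=0$. The dual of this group is the space of Higgs
fields which kill $L$. \Endproof

\subsection{}

We recall the quantization of the Hitchin map (\cite{BD}, \cite{FBZ}; for
marked curves see \cite{EFK}, Theorem 1.3 and \S 6). Let $\g=\mathfrak{sl}_2$,
and let $\Vac$ be the vacuum module of level $-2$ over the affine algebra of
$\g$. Its vectors define distributions at the base point of the affine
Grassmannian. The invariants of $\SL_2[[t]]$ in $\Vac$ form a polynomial ring
in the Sugawara vectors $q_0,q_1,\ldots$, where $q_j$ has weight $j+2$. Under
changes of the parameter $t$, the expression $\partial_t^2-\sum q_jt^j$
transforms as a projective connection. At an unmarked point of $X$ the
invariants act on half-densities on $\B$. This action is the composite of the
Taylor expansion $k[q_0,q_1,\ldots]\to\OO(S)$ and an embedding
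\[
  \OO(S)\subset\D,
\]
which does not depend on the point and induces the Hitchin map on symbols.

The vectors $q_j$ and their action are defined over a finitely generated
subring of $k$. So their transformation law and the description of their
action hold for almost all reductions. By Lemma \ref{freelem}, $\D$ is free
over $\OO(S)$ on either side, and the same holds for $\D_i$. From now on we
regard $H$ and $V$ as functions on $X_i^\circ$ with values in $\D_i$.

Let $\Aut^+$ be the group of substitutions $t\mapsto t+O(t^2)$.

\begin{lem}\label{primarylem}
  In characteristic $p$, let $w\in\Vac$ be invariant under
  $\SL_2[[t]]\rtimes\Aut^+$. If $w$ has weight $p-1$ (resp.\ $2p$), then it is
  a constant multiple of the value of $H$ (resp.\ $V$) at $t=0$.
\end{lem}

\proof The symbol of an $\SL_2[[t]]$-invariant vector is an invariant function
on $\g[[t]]$. An element of $\g[[t]]$ with nonzero constant term is conjugate
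to a companion matrix. So the symbol is a polynomial in the coefficients of
the determinant, i.e.\ in the symbols of the $q_j$. By induction on the order,
$w$ is a polynomial in the $q_j$.

The substitution $t\mapsto t+ct^{j+3}$ fixes $q_0,\ldots,q_{j-1}$ and changes
$q_j$ by $\pm c(j+1)(j+2)(j+3)/2$. Hence $w$ is determined by its restriction
to $q_0=\cdots=q_{p-4}=0$. In weight $p-1$ this restriction is a multiple of
$q_{p-3}$. In weight $2p$ it has the form
\[
  c_1q_{2p-2}+c_2q_{p-2}^2+c_3q_{p-3}q_{p-1}.
\]
The vector field $t^2\partial_t$ acts by $q_{j+1}\mapsto(j+4)q_j$, and
invariance gives $c_1=0$ and $c_2+c_3=0$. So in both weights the invariants
form a space of dimension at most one. The values of $H$ and $V$ are nonzero
invariants, since the $p$-curvature does not depend on a coordinate.
\Endproof

The next lemma is a version of the relation between opers and the center of
$\D_i$ which underlies \cite{BT}.

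\begin{lem}\label{centrallem}
  The elements $V_1,\ldots,V_n$ are central in $\D_i$.
\end{lem}

\proof The map $\iota(a)=a^p-a^{[p]}$ from the affine algebra to the center
of its enveloping algebra is $p$-linear and equivariant. On $\Vac$ it vanishes
for $a\in\g[[t]]$ and for the central generator. Apply $\iota$ to the Casimir
element of $\Sym^2(t^{-1}\g[[t]]/\g[[t]])$, and let the result act on the
vacuum. We obtain a nonzero vector of weight $2p$ to which Lemma
\ref{primarylem} applies. On differential operators on the line bundle
$\omega_\B^{-m}$, the elements $\iota(a)$ act through the $p$-curvature. So
this vector acts as a quadratic form in the $\partial_j^p$ with coefficients
in $K_i^p$. Hence $V$ takes a central value at every point of $X_i^\circ$.
\Endproof

\subsection{}

Let $K'$ be a finite extension of the fraction field of $K\otimes\OO^\circ$
over which the generic bundle $E$ is defined. We regard $y$ as a $K'$-point of
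$X$, and choose a parameter $t$ and a trivialization of $E$ at $y$. Let
$\Gamma/K'$ be the Schubert variety of the modifications $E'\subset E(y)$ of
$E$ at $y$ with trivial determinant. Let $h:\Gamma\to\B$ be the map given by
$E'$.

The surface $\Gamma$ is a quadric cone in $\PP^3$ with vertex $E'=E$. We have
$\omega_\Gamma\cong\OO(-2)$ and $h^*\omega_\B\cong\OO(-4)$. Near the vertex,
$E'=(1+u/t)E$ with $u$ nilpotent. Writing
\[
  u=\rho\begin{pmatrix}\ell&-\ell^2\\1&-\ell\end{pmatrix},
\]
we get coordinates $\ell,\rho$ on the blowup of the vertex, with exceptional
curve $\rho=0$. Let $\Delta$ be the rational function on $\Gamma$, equal to
$1$ at the vertex, for which $\Delta\,(\diff\ell\,\diff\rho)^2$ has the same
divisor as $h^*\vol$.

In characteristic $p$, the pullback $h^*\D_i$ has its usual flat connection.
For a rational function $\gamma$ on $\Gamma$ which is regular at the vertex we
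put
\[
  e(\gamma):=\partial_\ell^{p-1}\partial_\rho^{p-1}
     (\gamma\Delta^{-m}\otimes1)\big|_{\ell=\rho=0}\;\in\;K_i'\otimes_{K_i}\D_i.
\]
The map $e$ is $K_i'$-linear, and $e(h^*f)=e(1)f$ for $f\in K_i$.

\begin{lem}\label{heckelem}
  We have $e(1)=cH$ for a nonzero scalar $c\in K_i'$.
\end{lem}

\proof The operator $e(1)$ has order at most $p-1$, because $h$ contracts the
curve $\rho=0$. Hence it is determined by its action on sections of
$\omega_\B^{-m}$. This action is as follows. One pulls the section back to a
section of $\omega_\Gamma^{1-p}$, applies the Cartier operator to get a function
on the Frobenius twist of $\Gamma$, and evaluates at the vertex. So $e(1)$ is
given by a distribution of order $<p$ on the affine Grassmannian, i.e.\ by a
vector $w\in\Vac$.

The isomorphism $h^*\omega_\B^{-m}\cong\omega_\Gamma^{1-p}$ is unique up to a
scalar. Therefore $w$ is an eigenvector for all automorphisms of the formal
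disk with its bundle. In particular, it is homogeneous and invariant under
$\SL_2[[t]]\rtimes\Aut^+$. Its symbol of order $p-1$ is
$\partial_\ell^{p-1}\tr(\Phi(y)u/\rho)^{p-1}|_{\ell=0}$. This does not vanish if
$\Phi(y)$ is diagonal and nonzero. So $w$ is nonzero of weight $p-1$, and Lemma
\ref{primarylem} applies. \Endproof

\begin{prop}\label{relationprop}
  Let $f\in K$. There exist $d_0,\ldots,d_3\in\D\otimes\OO^\circ$, not all
  zero, such that for almost all $i$
  \[
     d_0H+d_1H'+d_2H''+d_3Hf=0.
  \]
\end{prop}

\proof The surface $\Gamma$ is a generic fiber of the space of triples
$(E,y,E')$. Let $\Theta$ be the coherent sheaf on $\Gamma$ of vector fields on
this space which are tangent to the fibers of $h$. These fibers are locally
trivial families of quadric cones over $X^\circ$. So $\Theta$ surjects onto
$\OO_\Gamma\,\partial$, with kernel $\Theta_0$, say. Its sections lift to the
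blowup and are tangent to $\rho=0$.

Choose an effective divisor on $\B$ which dominates the polar divisors of $f$
and $\vol$, and let $Z$ be a large multiple of its pullback to $\Gamma$. This is a
nonzero effective divisor which avoids the vertex, so it is ample. Put
$T:=H^0(\Gamma,\OO(Z))$. Let
\[
  \eta=\eta_0\partial+\sum_j\eta_j\partial_j+\eta_\ell\partial_\ell
       +\eta_\rho\partial_\rho\;\in\;H^0(\Gamma,\Theta(Z)).
\]
Then $\eta_0,\ldots,\eta_n\in T$. Let $\dv\eta$ be the divergence with respect
to $\Delta^{1/2}\diff\ell\,\diff\rho\,\diff y\,\vol$. It also lies in $T$,
because $\Theta$ is tangent to $Z$ and to the divisor of this form. We claim
that in characteristic $p$
\begin{equation}\label{releq}
  e(\eta_0)'+\sum_j\partial_j\cdot e(\eta_j)=e(\dv\eta).
\end{equation}
Indeed, $\eta$ kills $1\otimes1\in h^*\D_i$. Summing over all coordinates, we
get
\[
  \sum\nolimits_\bullet\partial_\bullet(\eta_\bullet\Delta^{-m}\otimes1)
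   =(\dv\eta)\,\Delta^{-m}\otimes1.
\]
Apply $\partial_\ell^{p-1}\partial_\rho^{p-1}$ and put $\ell=\rho=0$. The
operator $\partial_\ell^p$ acts by zero on the restriction of $h^*\D_i$ to
$\rho=0$, since $h$ is constant there. The operator $\partial_\rho^p$ is linear
over the functions, and $\rho$ divides $\eta_\rho$. So the terms belonging to
$\ell$ and $\rho$ disappear. This proves \eqref{releq}.

Next we take $\eta$ in $\Theta_0(Z)$. The symbol of the relation
\eqref{releq} is $\sum\xi_j\eta_j$. These symbols come from a map
$\Theta_0\to\OO_\Gamma$ over $K'(\xi)$. We claim that its cokernel has length
$3$. Note that $\Phi(y)$ is regular semisimple, by Lemma \ref{freelem}.

Near the vertex, $\Theta_0$ contains the Euler field and the fields of the
adjoint action on the cone. Up to sign, their images have linear parts
$\tr(\Phi(y)u)$ and $\tr(\Phi(y)[a,u])$, for $a\in\g$. These span all linear
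forms. So the vertex contributes $1$.

Elsewhere, $\Theta_0$ is generated by the traceless endomorphisms $a$ of $E'$ on
the formal disk, and $a$ maps to $\pm{\rm res}\tr(a\Phi)$. These functions
vanish if and only if $\Phi$ preserves $E'$. This happens at two points, where
one eigenline of $\Phi$ is multiplied by $t$ and the other by $t^{-1}$. The
tangent space of $\Gamma$ at these points is a sum of root spaces, on which
$\ad\Phi$ is invertible. So both points are reduced, and the claim follows.

By Serre's vanishing theorem, the symbols of our relations span a subspace of
codimension $3$ in $T\otimes K'(\xi)$. Hence the left module over
$K'\otimes_K\D$ generated by $T$, subject to these relations, has rank at most
$3$. By the same theorem, every element of $T$ occurs as an $\eta_0$. It now
follows from \eqref{releq} and Lemma \ref{heckelem} that $H$, $H'$, $H''$ and
$Hf$ are, up to a common factor, the reductions of four fixed elements of this
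module. (The factor $c$ lies in $k_i$, since the vector $w$ is given by a
universal formula in $\ell$ and $\rho$.) These elements are linearly dependent.
To finish the proof, we expand the coefficients of a relation in a basis of $K'$
over the fraction field of $K\otimes\OO^\circ$ and clear denominators.
\Endproof

\section{The bimodule of periods}\label{bimodsec}

\subsection{}

We keep the notation of \S \ref{limitsec}. Let $\DD$ be the skew field of
fractions of $\D$, and put $\A:=\DD\otimes_k\OO^\circ$. This is a Noetherian
domain, finite over a polynomial ring in one variable over $\DD$. Therefore a
finitely generated torsion $\A$-module has finite dimension over $\DD$.

Let $\M$ be the group of finite sums $\sum d\,H^{(j)}d'$, with
$d\in\D\otimes\OO^\circ$ and $d'\in\D$, modulo those sums whose reduction
vanishes for almost all $i$. Put $\MM:=\DD\otimes_\D\M$. This is a left
$\A$-module with a derivation $\partial$ and a commuting right action of $\D$.
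By \eqref{Psieq}, the map $v\mapsto\tr(v\Psi)$ gives a horizontal homomorphism
\[
  \EE:=\DD\otimes_{\OO(S)}H^0(X^\circ\times S,\Ad)\;\longrightarrow\;\MM.
\]
The module $\EE$ is free of rank $3$ over $\A$, and its image is generated by
$H,H',H''$.

\begin{lem}\label{torsionlem}
  This homomorphism is injective, and its cokernel is torsion.
\end{lem}

\proof Suppose that $H,H',H''$ satisfy a relation over $\A$. Since $\D$ is free
over $\OO(S)$, they satisfy one over $\OO(S)\otimes\OO^\circ$. Such relations
define a nonzero proper subconnection of $\Ad$ over the generic point of $S$.
Embed $k$ into $\CC$. Then the adjoint monodromy is reducible on a Zariski
dense open subset of $S(\CC)$. But it is irreducible in a neighborhood of the
point given by the Fuchsian uniformization. This proves injectivity.

The elements $d\in\D$ for which $(\EE+\EE d)/\EE$ is torsion form a subring.
It contains $\OO(S)$. It contains $K$ by Proposition \ref{relationprop},
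because the torsion of $\MM/\EE$ is stable under $\partial$. So it contains
the commutators $[\beta_l,s_j]$. By Lemma \ref{freelem}, their symbols
$\partial\beta_l/\partial\xi_j$ span all linear forms in $\xi$. Hence the
subring is $\D$. \Endproof

\begin{prop}\label{bimodprop}
  The left $\DD$-vector space $\KK:=\DD\otimes_{\OO(S)}\Hc$, of dimension
  $2n$, embeds into $\MM/\partial\MM$. The right action of $\D$ preserves it
  and makes it into a $\DD$-bimodule.
\end{prop}

\proof Let $0\neq d\in\D$. Right multiplication by $d$ is injective on $\MM$.
So $\MM/\EE d$ is torsion, by Lemma \ref{torsionlem}. It is a union of
finitely generated submodules stable under $\partial$, and these have finite
dimension over $\DD$. On such a submodule $\partial$ is injective, hence
bijective. Indeed, if $\partial v=0$ and $v\neq0$, then $v,yv,y^2v,\ldots$ are
linearly independent. It follows that
\[
  \EE d/\partial\EE d\;=\;\MM/\partial\MM\;=\;\EE/\partial\EE,
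\]
and that $d$ acts bijectively on this group.

The residues of $\nabla$ on $\Ad$ are nilpotent, and $k$ has characteristic
zero. So the usual reduction of pole orders works over $\OO(S)$. It identifies
$\KK$ with the space of classes in $\EE/\partial\EE$ which become exact over
$\DD(\!(t)\!)$ at each point of $X-X^\circ$, where $t$ is a local parameter.
Since $\DD(\!(t)\!)$ is a skew field,
$\DD(\!(t)\!)\otimes_\A\EE=\DD(\!(t)\!)\otimes_\A\MM$. Hence $d$ preserves
$\KK$. It acts injectively, and therefore bijectively. \Endproof

\subsection{}

Let $R=q^{-1/2}+\cdots$ be the Gelfand--Dickey series, i.e.\ the formal
solution of
\[
  qR^2+\tfrac14R'^2-\tfrac12RR''=1
\]
in decreasing degrees in $q$ and its derivatives. Its coefficients lie in
$\ZZ[1/2]$. By \eqref{Psieq}, we have $H=V^{1/2}R$ in characteristic $p$.

We regard $R$ as a formal microdifferential operator. Such an operator is a
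series of symbols, homogeneous of decreasing degrees in $\xi$, and products
are given by Leibniz' formula. The symbols of $R$ lie in
\[
  \OO^-:=\bar q^{1/2}\,\bigl(K(\xi)\otimes_k\OO^\circ\bigr)[1/\bar q].
\]
By Lemma \ref{centrallem}, $V^{1/2}$ is central, and it is killed by
$\partial$. So a relation $\sum d\,H^{(j)}d'=0$ in $\M$ implies
$\sum d\,R^{(j)}d'=0$ for almost all $i$. Considering one homogeneous
component at a time, we see that the latter relation holds in characteristic
zero as well.

Put $\Pc:=\OO^-/\partial\OO^-$. This is the anti-invariant de Rham cohomology
of an open part of the spectral curve $\Sigma:z^2=\bar q$. Let $\hat\Pc$ be the
space of series of homogeneous elements of $\Pc$ of decreasing degrees. It is a
$\DD$-bimodule by Leibniz' formula, in which derivatives are taken with the
Gauss--Manin connection. Replacing $H$ by $R$, we obtain a homomorphism of
bimodules
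\[
  \Pi:\KK\longrightarrow\hat\Pc.
\]
We write $\sigma(v)$ for the leading term of $\Pi(v)$. The component of
$\Pi(vs_j-s_jv)$ of degree one less is the Gauss--Manin derivative of
$\sigma(v)$ with respect to $\xi_j$. We call a subspace {\em horizontal} if it
is stable under these derivatives.

For $n\geq2$, let $\Gc\subset\Pc$ be the anti-invariant part of the cohomology
of the complete curve $\Sigma$. It has dimension $2n$. The classes
$\sigma(\phi_j)=\phi_j/z$ span its subspace $\Gc^1$ of holomorphic forms.

For $n=1$ we modify these definitions. Write $\phi_1=\diff x^2$, where
$\diff x$ is the invariant form on an elliptic curve. This curve is $X$ if
$(g,r)=(1,1)$, and the double cover branched at $D$ if $(g,r)=(0,4)$. Then
$\Pc$ is $\beta_1^{1/2}K(\xi)$ times a constant space. In the coordinate $x$,
the potential $q^\circ$ is $-\wp(x)/4$ (resp.\ $-\wp(2x)$) plus a constant, and
\[
  \Pi(\phi_1)=\beta_1^{-1/2}e_1+\beta_1^{-3/2}e_2+O(\beta_1^{-5/2}),\qquad
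  e_1=[\diff x],\quad e_2=-\tfrac12[q^\circ\diff x].
\]
The classes $e_1,e_2$ are independent. Let $\Gc$ be the subspace of $\Pc$ which
they define. We compose $\Pi$ with a constant projection onto $\Gc$, and we
assign the degree $2$ to $e_2$. Then $\Gc^1$ is the line spanned by
$\sigma(\phi_1)=\beta_1^{-1/2}(e_1+\beta_1^{-1}e_2)$.

Choose an embedding $K\subset\CC$. On a small general ball in $\xi$-space, the
connection identifies $\Gc$ with a constant space $G\cong\CC^{2n}$. Then $\Gc^1$
becomes a family of subspaces $G^1_\xi\subset G$ of dimension $n$.

\begin{lem}\label{monolem}
  Let $W\subset G$ be a subspace of dimension $n$. Then $W\cap G^1_\xi=0$ for
  general $\xi$. In particular, $\Gc^1$ lies in no proper horizontal subspace
  of $\Gc$.
\end{lem}

\proof For $n=1$ this is clear. Let $n\geq2$. The family of spectral curves is
pulled back from an open subset of $Q$ by a dominant map. We first show that
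its monodromy is Zariski dense in $\Sp(G)$. This is a standard
Picard--Lefschetz argument; compare \cite{BS}.

Suppose that $2g+r\geq5$, so that $\Omega_X^2(D)$ is very ample. A general
pencil defines a simply branched map $X\to\PP^1$. The vanishing cycles are the
preimages in $\Sigma$ of arcs in $X$. Each arc joins two zeros of $\bar q$, or
a zero and a marked point. The arcs form a connected graph without loops,
whose vertices are the branch points of $\Sigma$. This graph is a deformation
retract of the complement in $X$ of the fiber over $\infty$. So the vanishing
cycles $\delta_j$ span $G$.

Two cycles have nonzero intersection number if their arcs have exactly one
common end point. It follows that their intersection graph is connected. The Lie
algebra of the algebraic monodromy group contains the elements
$\delta_j^2\in\Sym^2G=\mathfrak{sp}(G)$. Taking brackets along shortest paths in
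the intersection graph, we obtain all products $\delta_j\delta_l$. This proves
the density.

For $(g,r)=(1,2)$ or $(2,0)$, all elements of $Q$ descend along a double cover
$X\to\PP^1$. This identifies the local system with the one of type $(0,5)$ or
$(0,6)$, and the density follows.

The subspaces $W$ which meet every $G^1_\xi$ form a closed subset of the
Grassmannian. By analytic continuation it is invariant under the monodromy, and
hence under $\Sp(G)$. If it is nonempty, it contains a fixed point of a Borel
subgroup, which is a Lagrangian. It then contains all Lagrangians. But
$G^1_\xi$ has a Lagrangian complement. \Endproof

\begin{lem}\label{basislem}
  There is a basis $v_1,\ldots,v_{2n}$ of $\Hc\otimes k(S)$, with $v_j=\phi_j$
  for $j\leq n$, such that the $\sigma(v_j)$ form a basis of $\Gc$.
\end{lem}

\proof Extend $\phi_1,\ldots,\phi_n$ to a maximal family $v_1,\ldots,v_l$ in
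$\Hc\otimes k(S)$ with independent leading terms. Then $l\leq2n$. For
$v\in\Hc\otimes k(S)$, the series $\Pi(v)$ is represented by a formal function
of the commuting operators $\beta_j$. So $\sigma(v)$ is pulled back from $Q$,
and it is a combination of the $\sigma(v_j)$ with homogeneous coefficients in
$k(\beta)$. By successive approximation, $\Pi(v)$ is a combination of the
$\Pi(v_j)$ with microdifferential coefficients.

It follows that the $\sigma(v_j)$ span the leading terms of all of $\Pi(\KK)$.
As $\Pi(\KK)$ is a bimodule, this span is horizontal. It contains $\Gc^1$, and
therefore $\Gc$. \Endproof

\subsection{}\label{tensorsec}

Let $a\geq2$. The tensor power $\KK^{\otimes an}$ over $\DD$ has the left basis
$v_{j_1}\otimes\cdots\otimes v_{j_{an}}$. We divide the factors into $a$ blocks
of length $n$. Replacing each block by the corresponding minor of a generic
$n\times2n$ matrix turns a basis tensor into a polynomial. Let $P_0$ be the left
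span of those $\QQ$-linear combinations of basis tensors which give the zero
polynomial. Let $F_0$ be the left span of the basis tensors whose last two
blocks are both $v_1\otimes\cdots\otimes v_n$.

\begin{prop}\label{codimprop}
  For every $\epsilon>0$ there exists an $a$ such that every sub-bimodule
  $P\subset\KK^{\otimes an}$ containing $P_0$ satisfies
  \[
     \dim_\DD\KK^{\otimes an}/(P+F_0)\;\leq\;\epsilon\,\dim_\DD\KK^{\otimes an}/P.
  \]
\end{prop}

\proof Filter $\KK^{\otimes an}$ by the order of the coefficients plus the
degrees of the $\sigma(v_j)$. By Lemma \ref{basislem}, leading terms may be
regarded as elements of $\Gc^{\otimes an}$. For a left subspace $P$, let $\gr P$
be the span of its leading terms. It has the same dimension as $P$. Moving $s_j$
through the factors of a tensor, one sees that $v\mapsto vs_j-s_jv$ induces the
tensor product connection. So if $P$ is a sub-bimodule, then $\gr P$ is
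horizontal. On our ball it becomes a constant subspace of $G^{\otimes an}$.

Let $Y$ be the Grassmannian of $n$-dimensional quotients of $G$, and put
$B_a:=H^0(Y,\OO(a))$. Since $P\supset P_0$, the space
$B':=G^{\otimes an}/\gr P$ is a constant quotient of $B_a$. Let
$\lambda_\xi\in B_1$ be the section defined by $\wedge^nG^1_\xi$. The image of
$\gr F_0$ in $B'$ is that of $\lambda_\xi^2B_{a-2}$. We have
$\gr(P+F_0)\supset\gr P+\gr F_0$. So it suffices to show that this image has
codimension at most $\epsilon\dim B'$ for one value of $\xi$, and hence for
general $\xi$.

Choose an integer $b\geq n^2/\epsilon$. By Lemma \ref{monolem}, the
$\lambda_\xi$ have no common zero. Since $\dim Y=n^2$, we can choose
$\lambda_1,\ldots,\lambda_b$ among them such that at most $n^2$ vanish at any
point. A constant matrix all of whose minors are nonzero now defines a
surjection
\[
  \OO_Y^{\oplus n^2}\longrightarrow\bigoplus_{j=1}^b\OO_Y/(\lambda_j^2).
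\]
For large $a$, independent of $P$, it induces a surjection
$B_a^{\oplus n^2}\to\bigoplus_jB_a/\lambda_j^2B_{a-2}$. Pass to the quotient
$B'$. We find that the codimensions of the images of the $\lambda_j^2B_{a-2}$
add up to at most $n^2\dim B'$. One of them is therefore at most
$\epsilon\dim B'$. \Endproof

\section{Admissible indigenous bundles}\label{admsec}

\subsection{}

In this section we return to the notation of \S \ref{charpsec}.

\begin{lem}\label{nulem}
  We have $(p/6)^n\leq\nu(p)\leq p^n$.
\end{lem}

\proof The upper bound is clear. Let $X_0$ be a totally degenerate stable curve
of type $(g,r)$. It has $n$ nodes, and the squares of the exponent differences
at the nodes are coordinates on its space of indigenous bundles. Prescribe at
each node an even exponent difference between $0$ and $(p-1)/3$. There are at
least $(p/6)^n$ choices.

On each component we get a hypergeometric equation whose exponent differences
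$a_1,a_2,a_3$ have an even sum $\leq p-1$. By \cite{BW}, Example 5.7, its
$p$-curvature is nilpotent and nonzero, and $H$ vanishes to the orders
$a_1,a_2,a_3$ at the three special points. The degree of $H$ on a component is
$p-1$. Hence the zero scheme of $H$ has length $<p$ at every point of $X_0$,
including the nodes.

Deform $X_0$ to the generic curve. By flatness, each of these bundles is the
specialization of a nilpotent indigenous bundle. The Hasse invariant of such a
bundle has no zero of order $\geq p$. So the bundle is admissible. \Endproof

\subsection{}

Let $\Cc$ be the stack of marked curves over $\ZZ[1/2]$ together with a stable
Higgs bundle $(E,\theta)$ of rank two. We require that $\det E=\olog$, that
$\theta:E\to E\otimes\olog$ has nonzero residues, and that
$\tr\theta=\det\theta=0$. This is a Deligne--Mumford stack of finite type. Let
$\Cc^\adm$ be the open substack where $\theta$ has no zero, and let $\bar\Cc$ be
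its schematic closure.

\begin{lem}\label{boundarylem}
  Over the stack of marked curves, $\Cc^\adm$ is smooth of relative dimension
  $n$, and the fibers of $\bar\Cc-\Cc^\adm$ have dimension at most $n-1$.
\end{lem}

\proof On $\Cc^\adm$, the kernel $L$ of $\theta$ is a line bundle with
$L^2\cong\OO$, and $E\otimes L$ is an arbitrary extension of $\olog$ by $\OO$.
This gives the first statement.

As a section of $\Sym^2E$, the field $\theta$ is the square of a nonzero section
$s$ of $E\otimes L$. Hence at a point of $\bar\Cc-\Cc^\adm$ there are two
possibilities. Either $\theta=s^2$, where $s\neq0$ has a zero, or $\theta=0$ and
$E\otimes L$ has a section $s\neq0$. Let $D'$ be the divisor of $s$, of degree
$j$. Then $E\otimes L$ is an extension of $\olog(-D')$ by $\OO(D')$. These
extensions form a stack of dimension $j-\chi(\olog^{-1}(2D'))=n-j$. In the first
case $j\geq1$. In the second case we lose one more dimension by scaling $s$.
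\Endproof

We recall the inverse Cartier transform (\cite{OV}), in the form given in
\cite{LSZ}. Let $\Fr:X\to X^{(p)}$ be the relative Frobenius, and let
$X=X_1\cup X_2$ be an affine covering. Choose homomorphisms
$\zeta_j:\Fr^*\olog\to\olog$ on $X_j$ which split the Cartier operator, and
write $\zeta_1-\zeta_2=\diff\tau$. Given $(E,\theta)$ on $X^{(p)}$, equip
$\Fr^*E|_{X_j}$ with the connection $\nabla^{\rm can}+\zeta_j\Fr^*\theta$, and
glue by $1+\tau\Fr^*\theta$. Since $\theta^2=0$, the result is a flat bundle
$\E$ with $\Psi=\Fr^*\theta$.

Conversely, suppose that $\Psi$ and the residues of a flat bundle have trace and
determinant zero. Then $\nabla-\zeta_j\Psi$ has no poles and no $p$-curvature,
and Cartier descent applies. The two constructions are inverse to each other,
also in families.

We realize an indigenous bundle as the bundle of $1$-jets of $\olog^m$. It has
determinant $\olog^p$ and Hodge subbundle $\olog^{m+1}$, and it is stable as a
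flat bundle. So we get a map from $N$ to the fiber of $\Cc$ over $X^{(p)}$. It
is injective on points and on tangent vectors. By \eqref{Ceq}, the pullback to
$N$ of the sheaf of relative differentials of $\Cc$ is the cokernel of the
transpose of $C$. Let $\mathcal I$ be the $n$th Fitting ideal of this sheaf.
Then
\[
  I=\mathcal I\cdot A,
\]
and $\mathcal I$ is the unit ideal on $\Cc^\adm$.

\begin{prop}\label{admprop}
  For every $a\geq1$ there is a constant $c=c(g,r,a)$ such that, for every curve
  of type $(g,r)$ in any characteristic $p>2$,
  \[
     \dim_kI^a\;\geq\;\nu(p)-c\,p^{n-1}.
  \]
  The admissible part of $N$ has length at most $\nu(p)$.
\end{prop}

\proof Deform $X$ over $k[[t]]$ to a curve for which the admissible part of $N$
has length $\nu(p)$. The second statement follows, since admissibility is an
open condition. The schematic closure of the admissible part of the generic
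fiber has a special fiber $\Spec A^\circ\subset N$ of length $\nu(p)$. It maps to
$\bar\Cc$. As $I^a$ surjects onto $I^aA^\circ$, it suffices to show that
$N':=\Spec(A^\circ/I^aA^\circ)$ has length $O(p^{n-1})$.

Fix, independently of $p$ and $X$, an \'etale covering of the stack of marked
curves on which the universal curve has two affine charts as above, with $\olog$
trivial on each. Over it, fix an affine \'etale atlas $\Spec\Lambda$ of $\Cc$
such that $E$ is trivial on both charts. This is possible by \cite{DS}, Theorem
3. Fix also an embedding of the atlas into an affine space. The scheme $N$ lifts
to a closed subscheme of the fiber of the atlas over $X^{(p)}$. Let $Z$ be the
subscheme of this fiber cut out by $\bar\Cc$ and $\mathcal I^a$. It contains $N'$
and is defined by equations of bounded degree. By Lemma \ref{boundarylem},
$\dim Z\leq n-1$.

Consider the condition $\Hom(\olog^{m+1},\E)\neq0$ on $Z$. Since $\E$ is stable
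as a flat bundle, the image of a nonzero homomorphism is not horizontal.
Comparing degrees, we see that it is a subbundle whose Kodaira--Spencer map is an
isomorphism. So $\E$ is a nilpotent indigenous bundle. Therefore the condition
holds at only finitely many points of $Z$.

By Riemann--Roch we may change $\tau$ by a coboundary so that its poles have order
$O(p)$. The entries of the transition matrix of $\E\otimes\olog^{-m-1}$ are then
combinations of a fixed finite set of elements of $\Lambda$. The coefficients are
functions on $X$ with poles of order $O(p)$. A global section is given by two
vectors of functions with poles of order $O(p)$, related by this matrix. So
$\Hom(\olog^{m+1},\E)$ is the kernel of a matrix of size $O(p)$ whose entries have
bounded degree. The minors which express that this kernel is nonzero have degree
$O(p)$. They vanish on the scheme $N'$, because of the Hodge subbundle.

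Thus $N'$ lies in a finite subscheme of $Z$ defined by equations of degree $O(p)$.
General combinations of the equations of $Z$ define a complete intersection of
bounded degree and dimension $n-1$ which contains $Z$. We cut it by $n-1$ general
combinations of all our equations. The result is finite and contains $N'$. By
B\'ezout's theorem, its length is $O(p^{n-1})$. \Endproof

\section{Ordinary indigenous bundles}\label{ordsec}

\subsection{}

The following lemma is a variant of the construction of the Harder--Narasimhan
filtration.

\begin{lem}\label{HNlem}
  Let $M$ be a bimodule over a skew field $\DD$, of finite left dimension. Let
  $\rk$ be a nonnegative real function on the left subspaces of $M$, with
  $\rk(0)=0$, such that
  \[
    \rk(F_1+F_2)+\rk(F_1\cap F_2)\leq\rk F_1+\rk F_2,\qquad
    \rk(F_1d)=\rk F_1\quad(d\in\DD^\times).
  \]
  Let $0<\epsilon<1$, and let $F$ be a left subspace with
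  $\dim M/(P+F)\leq\epsilon\dim M/P$ for every sub-bimodule $P$. Then
  $\rk F\geq(1-\epsilon)\rk M$.
\end{lem}

\proof We use induction on $\dim M$, and may assume that $M\neq0$. Let $\mu$ be
the infimum of $\rk F_1/\dim F_1$ over all $F_1\neq0$, and put
$\rk':=\rk-\mu\dim$. This function satisfies the same hypotheses as $\rk$. Let
$j\geq1$ be the largest dimension in which it has infimum zero. Choose $c>0$ such
that $\rk'\geq c$ in all larger dimensions.

Two distinct subspaces of dimension $j$ with $\rk'<c/2$ would have a sum with
$\rk'<c$. So there is exactly one such subspace $P$. It is a sub-bimodule, and
$\rk'P=0$. The induction hypothesis for $M/P$ gives
\[
  \rk'F\geq\rk'(P+F)\geq(1-\epsilon)\rk'M.
\]
Adding $\mu\dim F\geq(1-\epsilon)\mu\dim M$, we obtain the lemma. \Endproof

\begin{prop}\label{rankprop}
  Let $X_i$ be a sequence as in \S \ref{limitsec}, and let $0<\epsilon<1$. There
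  exists an $a$ such that
  \[
     \lim_i\frac{\dim J_i^2A_i}{p_i^n}\;\geq\;
     (1-\epsilon)\,\lim_i\frac{\dim I_i^a}{p_i^n}.
  \]
\end{prop}

\proof By Lemma \ref{centrallem}, $\bar\D_i:=\D_i/(V_1,\ldots,V_n)$ is a ring.
It is a right $K_i$-vector space of dimension $(2p)^n$, on which $\D_i$ acts from
the left. By Lemma \ref{freelem}, it is free of rank $2^n$ over
$A_i\otimes K_i$. Let $\R$ be the ring of sequences of $K_i$-linear endomorphisms
of $\bar\D_i$, modulo those whose rank divided by $(2p_i)^n$ has limit zero.

Let $0\neq d\in\D$. Its symbol divides a nonzero homogeneous polynomial
$f\in K[\beta]$. Therefore
\[
  \dim\bar\D_i/d\bar\D_i\;\leq\;2^n\dim K_i[\beta]/(f,\beta_1^p,\ldots,\beta_n^p)
  \;\leq\;2^n\deg(f)\,p^{n-1}.
\]
(For the second inequality, replace $f$ by its leading monomial.) So $d$ is
invertible in $\R$, and we get an embedding $\DD\subset\R$.

Let $F\subset\R$ be a left $\DD$-subspace of finite dimension. Choose generators
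of $F$, and define $\rk F$ as the limit of the codimension of their common kernel,
divided by $(2p_i)^n$. This does not depend on the generators. The function $\rk$
satisfies the hypotheses of Lemma \ref{HNlem}, as one sees by choosing bases of
$F_1$ and $F_2$ which extend a basis of $F_1\cap F_2$. If the generators lie in
$A_i$ and generate the ideal $\mathfrak a_i$, then
$\rk F=\lim\dim\mathfrak a_i/p_i^n$. This holds because $A_i$ is Gorenstein.

Choose $y_1,\ldots,y_n\in X^\circ(k)$ with $\det(\phi_j(y_l))\neq0$. Applying
$\partial^{p-1}$ and evaluating at $y_l$ gives a homomorphism of $\D$-bimodules
$\M/\partial\M\to\R$. By Proposition \ref{bimodprop}, it induces a homomorphism of
$\DD$-bimodules $C_l:\KK\to\R$. On $\Hc$, the $C_l$ are coordinates for the map
$C$ of \eqref{Ceq}. Let $a$ be as in Proposition \ref{codimprop}, and let
$\kappa:\KK^{\otimes an}\to\R$ be the product of $a$ copies of the map
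\[
  w_1\otimes\cdots\otimes w_n\;\longmapsto\;
  \sum_{\pi\in S_n}{\rm sgn}(\pi)\,C_{\pi(1)}(w_1)\cdots C_{\pi(n)}(w_n).
\]
This is a homomorphism of bimodules. The elements $C_l(v_j)$ commute with each
other. Hence $\kappa$ kills the subspace $P_0$ of \S \ref{tensorsec}.

By Proposition \ref{codimprop}, Lemma \ref{HNlem} applies to
$M:=\kappa(\KK^{\otimes an})$ and $F:=\kappa(F_0)$. The space $M$ is spanned by
the products of $a$ maximal minors of $C$. So $\rk M=\lim\dim I_i^a/p_i^n$. On the
other hand $F\subset\R J^2$, so that $\rk F\leq\lim\dim J_i^2A_i/p_i^n$. The
proposition follows. \Endproof

\subsection{}

We can now prove our main result.

\begin{thm}\label{mainthm}
  Let $2g-2+r>0$, $n=3g-3+r$ and $\epsilon>0$. There exists
  $p_0=p_0(g,r,\epsilon)$ with the following property. Let $X$ be any smooth curve
  of type $(g,r)$ over an algebraically closed field of characteristic $p\geq p_0$.
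  Then the number $\nu(X)$ of nilpotent ordinary indigenous bundles on $X$ satisfies
  \[
      (1-\epsilon)\,\nu(p)\;\leq\;\nu(X)\;\leq\;\nu(p).
  \]
  Moreover, $(p/6)^n\leq\nu(p)\leq p^n$.
\end{thm}

\proof For $n=0$ the scheme $N$ is a single reduced point, which is admissible
(\cite{BW}, Example 4.5). Let $n\geq1$. The upper bound and the last statement are
Proposition \ref{admprop} and Lemma \ref{nulem}.

Suppose that the lower bound fails for a sequence of curves $X_i$ with
$p_i\to\infty$. Then $\epsilon<1$. We apply Proposition \ref{rankprop} with
$\epsilon/2$. Together with Lemma \ref{J2lem} and Proposition \ref{admprop}, it
gives
\[
  \lim_i\nu(X_i)/p_i^n\;\geq\;(1-\epsilon/2)\lim_i\nu(p_i)/p_i^n.
\]
The limit on the right is at least $6^{-n}$. This contradicts the choice of the
$X_i$. \Endproof

The number of admissible points lies between $\nu(X)$ and $\nu(p)$. So the
correspondence of \cite{BW}, Theorem 4.11, gives the following.

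\begin{cor}
  Fix $(g,r)$. For all sufficiently large $p$, every smooth curve of type $(g,r)$
  in characteristic $p$ is hyperbolically ordinary. The number of equivalence
  classes of deformation data on it with signature $(0,\ldots,0)$, whose
  singularities are the marked points, is $(1-o(1))\,\nu(p)$, uniformly in the curve.
\end{cor}

\begin{exa}
  Let $X=\PP^1$ with marked points $0,1,\lambda,\infty$. The scheme $N$ is defined
  by a polynomial of degree $p$ in $\beta$. Its roots are the accessory parameters
  for which
  \[
     \bigl(t(t-1)(t-\lambda)\,u'\bigr)'+(t-\beta)\,u=0
  \]
  has a nonzero polynomial solution. All of them are admissible (\cite{BW}, Lemma
  6.2), so $\nu(p)=p$. Proposition 6.4 of \cite{BW} is the statement that one of the
  roots is simple. By Theorem \ref{mainthm}, the number of simple roots is $p-o(p)$,
  uniformly in $\lambda\neq0,1$.
\end{exa}

\end{document}
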